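# THH and the denominators of idempotents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a prime, $M$ a monoid, and $e$ an idempotent matrix over $\mathbb Q[M]$ such that $p^ke$ is $p$-integral, where $k\ge1$. We prove that the Hattori–Stallings rank of $e$ becomes $p$-integral when pushed forward along $g\mapsto g^{p^{2k-1}}$. This follows from an estimate valid over the $p$-adic Banach algebra of $M$. For groups, the estimate settles a conjecture of Farkas, in an effective form: in characteristic zero, a prime dividing the denominator of the trace of an idempotent is the order of an element of the group. It also extends a theorem of Frobenius from finite groups to all groups. The proof iterates the cyclotomic shift, of which $\mathrm{THH}(\mathcal O_{\mathbb C_p})^\wedge_p$ is a fixed point.

## §0. Introduction

### §0.1. Background and main result

Let $G$ be a group and $F$ a field of characteristic zero. A matrix $e\in \mathrm M_n(F[G])$ can be written as $\sum_g e_g\,g$ with $e_g\in \mathrm M_n(F)$, and its *Kaplansky trace* is $\kappa(e):=\operatorname{tr}(e_1)$. The basic theorem about this invariant is the following (see [7] for an exposition).

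**Theorem 0.1.1** (Kaplansky [14], Zalesskii [22]). *If $e$ is idempotent, then $\kappa(e)$ is a rational number between $0$ and $n$, and it vanishes only if $e=0$.*

Averaging over a subgroup of prime order $p$ gives an idempotent of trace $1/p$. It has long been expected that denominators cannot occur without torsion of the corresponding order.

**Conjecture 0.1.2** (Farkas [10]). *If $e$ is idempotent and the prime $p$ divides the denominator of $\kappa(e)$, then $G$ contains an element of order $p$.*

For polycyclic-by-finite groups, this is a theorem of Cliff–Sehgal [8]. It also holds for groups satisfying the Farrell–Jones conjecture (see [1, §0.4]), and Lück [16] proved it for groups satisfying the Baum–Connes conjecture. Lück's argument treats all projections over $C^*_r(G)$. It cannot extend to every group, since such a projection is now known to be able to have irrational trace [19].

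The recent proof of the Bass trace conjecture [18] settles Conjecture 0.1.2 for torsion-free groups. That theorem says that Hattori–Stallings ranks vanish at elements of infinite order, and it does not control their denominators at elements of finite order. To our knowledge, the general case of Conjecture 0.1.2 has remained open in the literature.

The arguments of Zalesskii, Bass [2], and Linnell [15] reduce $e$ modulo a prime, or a power of it, and use the Frobenius. This is possible only at primes that do not divide the denominators of $e$, and at those primes Conjecture 0.1.2 is vacuous. Our main result shows that the Frobenius gives information at the remaining primes too, provided that it is applied sufficiently often. The result does not require inverses, or even finite support.

**Notation 0.1.3.** Let $\mathcal O$ be the ring of integers of $\mathbb C_p$, and let $v$ be the valuation with $v(p)=1$. For a monoid $M$, let $\mathcal O\langle M\rangle$ be the $p$-adic completion of $\mathcal O[M]$, and set $\mathbb C_p\langle M\rangle:=\mathcal O\langle M\rangle[1/p]$. The *coefficients* of a matrix $e=\sum_g e_g\,g$ over this ring are the entries of the matrices $e_g$.

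Call a subset $C\subseteq M$ *normal* if $gg'\in C$ implies $g'g\in C$. In a group, these are the unions of conjugacy classes. For $C$ normal and $q\ge1$, we set
$$
r_C(e):=\sum_{g\in C}\operatorname{tr}(e_g),\qquad C^{1/q}:=\{g\in M: g^q\in C\}.
$$
The subset $C^{1/q}$ is again normal. For $e$ idempotent, the numbers $r_C(e)$ make up the *Hattori–Stallings rank* of $e$.

**Theorem 0.1.4.** *Let $M$ be a monoid and $e\in \mathrm M_n(\mathbb C_p\langle M\rangle)$ an idempotent. Let $h\ge0$ be an integer such that every coefficient of $e$ has valuation at least $-h/2$. Then for every normal subset $C\subseteq M$ and every $j\ge0$,*
$$
v\big(r_{C^{1/p^j}}(e)\big)\ \ge\ -\frac{p^h-1}{2(p-1)\,p^{j}}.
$$
*In particular, if the coefficients of $e$ lie in $p^{-k}\mathbb Z_p$ with $k\ge1$, then $r_{C^{1/p^j}}(e)\in\mathbb Z_p$ for all $j\ge 2k-1$.*

**Remark 0.1.5.** The bound is independent of $M$, of $n$, and of the support of $e$. The averaging idempotent of a cyclic group of order $p^k$ shows that one needs $j\ge k$ in the last assertion. The threshold $2k-1$ is therefore optimal for $k=1$; we do not know whether it is optimal in general. A similar factor of two appears in Wilde's work [21] on zeros of characters of finite groups.

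### §0.2. Application: the conjecture of Farkas

In §3, we deduce Conjecture 0.1.2 from Theorem 0.1.4. We also locate the torsion in the support of the idempotent and bound its order.

**Theorem 0.2.1.** *Let $G$ be a group, $F$ a field of characteristic zero, and $e\in \mathrm M_n(F[G])$ an idempotent. Suppose that $p$ divides the denominator of $\kappa(e)$. Then:*

1. *The group $G$ contains an element of order $p$.*
2. *More precisely, embed the field generated by the coefficients of $e$ in $\mathbb C_p$, and let $k\ge1$ be an integer such that all coefficients have valuation at least $-k$. Then there is an element $g\ne1$ with $g^{p^{2k-1}}=1$ and $\operatorname{tr}(e_g)\neq0$.*

Statement (1) says that $\kappa$ carries $\mathrm K_0(F[G])$ into the ring $\Lambda^G$ obtained from $\mathbb Z$ by inverting the orders of the finite subgroups of $G$. This is the restriction to group algebras of Lück's modified trace conjecture [16]. Although that conjecture fails for the $C^*$-completion [19], integrality at $p$ does persist in the $p$-adic completion.

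**Theorem 0.2.2.** *If $G$ has no element of order $p$, then $\kappa(e)\in\mathcal O$ for every idempotent $e\in \mathrm M_n(\mathbb C_p\langle G\rangle)$.*

**Remark 0.2.3.** Theorem 0.1.4 and Theorem 0.2.1(2) involve the denominators of a particular matrix, which its class in $\mathrm K_0$ does not remember. We know of no way to deduce them from the Farrell–Jones or Baum–Connes conjecture, even when $M$ is a group satisfying both.

**Remark 0.2.4.** For $G$ torsion-free, Theorems 0.1.1 and 0.2.1 show that $0$ and $1$ are the only idempotents in $F[G]$. This case of Kaplansky's idempotent conjecture was first proved in [18]. Our argument is independent of that paper.

**Remark 0.2.5.** Suppose that the trivial $\mathbb Q[G]$-module has a finite resolution $P_\bullet$ by finitely generated projectives, and set $\chi(G):=\sum_i(-1)^i\kappa(P_i)$, as in [2]. By Theorem 0.2.1, every prime in the denominator of $\chi(G)$ is the order of an element of $G$. Compare Brown's results [6] on denominators of Euler characteristics, which require a torsion-free subgroup of finite index.

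### §0.3. Application: Frobenius's theorem for infinite groups

Let $g\in G$ have finite order prime to $p$. We write $S_p(g)$ for the set of elements of finite order whose prime-to-$p$ part is conjugate to $g$.

When $G$ is finite and $\chi$ is a character, it is classical that $|G|^{-1}\sum_{g'\in S_p(g)}\chi(g')$ is integral over $\mathbb Z_{(p)}$. This goes back to Frobenius [11]. For $g=1$ and $\chi=1$, it says that the order of a Sylow $p$-subgroup divides the number of elements of $p$-power order. These sums are of the form $r_{S_p(g)}(e)$, so the following result extends the classical one.

**Theorem 0.3.1.** *Let $G$ be any group, $F$ a field of characteristic zero, and $e\in \mathrm M_n(F[G])$ an idempotent. For every $g\in G$ of finite order prime to $p$, the element $r_{S_p(g)}(e)\in F$ is integral over $\mathbb Z_{(p)}$. In particular, if the centralizer of $g$ has no element of order $p$, then the Hattori–Stallings rank of $e$ at the conjugacy class of $g$ is integral over $\mathbb Z_{(p)}$.*

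### §0.4. The underlying result on cyclotomic spectra

Nikolaus–Scholze [17, §IV.4] associate to a connective cyclotomic spectrum $X$ its *shift* $\operatorname{sh}(X)=\tau_{\ge0}(X^{tC_p})$, together with a map $X\to\operatorname{sh}(X)$. For $p$ odd, Devalapurkar–Raksit [9] identify $\mathrm{THH}(\mathbb Z)^\wedge_p$ with the shift of the trivial cyclotomic spectrum on the connective image of J spectrum. The step that we borrow from them is in [9, §1.3]: since $\mathrm{THH}(\mathbb Z)^\wedge_p$ is its own shift, a map into it can be shifted to give another map into it.

We apply this step repeatedly, and to maps that are only $S^1$-equivariant. Since we need $p$-power roots, our target is $T:=\mathrm{THH}(\mathcal O)^\wedge_p$, which is also its own shift. An equivariant map $f:X\to T$ then gives a second one,
$$
\psi f:\ X\longrightarrow\operatorname{sh}(X)\xrightarrow{\ \tau_{\ge0}(f^{tC_p})\ }\operatorname{sh}(T)\simeq T .
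$$
When $X=\mathrm{THH}(B)$ for a ring $B$, passing to $\pi_0$ lets us evaluate such maps on elements of $B$, with values in $\mathcal O$.

**Theorem 0.4.1.** *Let $B$ be an associative $\mathcal O$-algebra, and let $\tau:\mathrm{THH}(B)\to T$ be an equivariant trace, i.e. an $S^1$-equivariant map that is $\mathrm{THH}(\mathcal O)$-linear in the sense of Definition 1.3.1. Let $x\in B$ and $a\in\mathcal O$ satisfy $x^2=ax$, where $v(a)=h/2$ for an integer $h\ge0$. Then for all $j\ge0$,*
$$
v\left(\frac{(\psi^j\tau)(x)}{a}\right)\ \ge\ -\frac{p^h-1}{2(p-1)\,p^{j}}.
$$
*In particular, if $\tau$ is a map of cyclotomic spectra, then $\tau(x)\in a\mathcal O$.*

We prove this in §1, and deduce Theorem 0.1.4 from it in §2. Here is the mechanism. The relation $x^2=ax$ has a universal example, whose cyclic bar construction contains, in each weight $m$, a mod $p$ homology sphere of dimension about $m$. Working in weight $m$ introduces a denominator $a^m$. On the other hand, the Euler class of the sphere is highly divisible, and each application of $\psi$ exhibits a further factor of it, of about the same size. Together, $h$ of these factors cancel the denominator up to an error independent of $m$.

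**Remark 0.4.2.** Cyclotomic structure was first applied to Hattori–Stallings ranks by Berrick–Hesselholt [3], who recovered Linnell's theorem from it. The analysis of cyclic bar constructions one weight at a time follows Hesselholt–Madsen [13], and our spheres have the mod $p$ homology of the finite subset spaces of the circle, computed by Tuffley [20]. The expectation that $\mathrm{THH}(B)$ detects idempotents of $B[1/p]$ comes from Bhatt–Clausen–Mathew [4] and from [9, Theorem 0.4.2]. None of these results is used in the proofs below.

### §0.5. Conventions

1. The prime $p$ is arbitrary; in particular, $p=2$ is allowed.
2. An *equivariant* spectrum or space is a functor out of $BS^1$. For a space $K$, we write $\mathbb S[K]:=\Sigma^\infty_+K$. Unadorned tensor products are over $\mathbb S$.
3. A *cyclotomic spectrum* is an equivariant spectrum $X$ with an equivariant map $\phi_X:X\to X^{tC_p}$, where the target carries the residual action of $S^1/C_p\cong S^1$. We use that $\mathrm{THH}$ is a symmetric monoidal functor from $\mathbb E_1$-rings to cyclotomic spectra [17, §IV.2].
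4. The $p$-completion of a connective cyclotomic spectrum is again one, and the completion map is cyclotomic [17, Lemma I.2.9].

## §1. Shifting traces

This section proves Theorem 0.4.1. We set up the operator $\psi$ in §1.1, study the universal example in §1.2, and combine the two in §1.3.

### §1.1. The operator $\psi$

**Notation 1.1.1.** Let $A:=W(\mathcal O^\flat)$ be Fontaine's ring. It is an integral domain with a Frobenius automorphism $\varphi$ and a surjection $\theta:A\to\mathcal O$. Fix a compatible system $p^\flat=(p,p^{1/p},\dots)$ of $p$-power roots of $p$. Then $\xi:=p-[p^\flat]$ generates $\ker\theta$. For $j\ge0$, we set $\theta_j:=\theta\circ\varphi^{-j}$.

**Lemma 1.1.2.**

1. *For $0\le i<j$, we have $v(\theta_j(\varphi^i\xi))=p^{i-j}$.*
2. *An element of $A$ that is divisible by $(\varphi^i\xi)^{d_i}$ for each $0\le i<j$ is divisible by $\prod_{i<j}(\varphi^i\xi)^{d_i}$.*

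*Proof.* We have $\theta_j(\varphi^i\xi)=p-p^{1/p^{j-i}}$, which gives (1). The element $\varphi^i\xi$ generates $\ker\theta_i$, so it is a prime element of the domain $A$. By (1), no two of these primes are associates. This gives (2). ∎

The following is our main input.

**Theorem 1.1.3** (Hesselholt [12]; Bhatt–Morrow–Scholze [5, Theorem 6.1, Propositions 6.2 and 6.3]). *There are isomorphisms of graded rings*
$$
\pi_*(T)\cong\mathcal O[u],\qquad \pi_*(T^{hS^1})\cong A[u,t]/(ut-\xi),
$$
*with $u$ in degree $2$ and $t$ in degree $-2$. Moreover:*

1. *The map $\pi_0(T^{hS^1})\to\pi_0(T)$ is $\theta$.*
2. *The map $\phi_T:T\to T^{tC_p}$ is a connective cover; that is, $T\simeq\operatorname{sh}(T)$.*
3. *The two maps $\mathrm{can},\ \phi_T^{hS^1}:A\to\pi_0((T^{tC_p})^{hS^1})$ satisfy $\phi_T^{hS^1}=\mathrm{can}\circ\varphi$.*

**Construction 1.1.4.** For an equivariant spectrum $X$, let $H(X)$ be the group of homotopy classes of equivariant maps $X\to T$. Thus $H(\mathbb S)=A$. Since $T$ is $p$-complete, $H$ inverts maps that are equivalences modulo $p$. The multiplication of $T$ gives associative products
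$$
\boxtimes:H(X)\times H(X')\to H(X\otimes X').
$$

Now let $X$ be a connective cyclotomic spectrum. By Theorem 1.1.3(2), composition with $\phi_T$ identifies $H(X)$ with the homotopy classes of equivariant maps $X\to T^{tC_p}$. For $f\in H(X)$, we define $\psi f\in H(X)$ to be the unique class such that
$$
\phi_T\circ\psi f\simeq f^{tC_p}\circ\phi_X .
$$

**Lemma 1.1.5.** *The operator $\psi$ has the following properties.*

1. *It is additive, commutes with pullback along maps of connective cyclotomic spectra, and fixes the class of any cyclotomic map $X\to T$.*
2. *We have $\psi(f\boxtimes f')=\psi f\boxtimes\psi f'$.*
3. *On $H(\mathbb S)=A$, it is $\varphi^{-1}$.*

*Proof.* Statement (1) is immediate from the defining property.

For (2), recall that $\phi_{X\otimes X'}$ is $\phi_X\otimes\phi_{X'}$ followed by the lax monoidal structure map of $(-)^{tC_p}$. Hence $(f\boxtimes f')^{tC_p}\circ\phi_{X\otimes X'}$ is the product, in the ring $T^{tC_p}$, of $\phi_T\circ\psi f$ and $\phi_T\circ\psi f'$. As $\phi_T$ is an equivariant ring map, this product is $\phi_T\circ(\psi f\boxtimes\psi f')$.

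For (3), the map $\phi_{\mathbb S}$ is the class $\mathrm{can}(1)\in\pi_0((\mathbb S^{tC_p})^{hS^1})$. By naturality of $\mathrm{can}$ and Theorem 1.1.3(3), for $\lambda\in A$ we get
$$
\lambda^{tC_p}\circ\phi_{\mathbb S}=\mathrm{can}(\lambda)=\phi_T^{hS^1}(\varphi^{-1}\lambda).\qquad ∎
$$

**Notation 1.1.6.** For an equivariant space $K$, we abbreviate $H(K):=H(\mathbb S[K])$. For $\lambda\in A$, we let $\lambda_K\in H(K)$ be the pullback of $\lambda$ along $K\to *$. A class in $H(K)$ has a value in $\pi_0(T)=\mathcal O$ at each point of $K$, and the value of $\lambda_K$ is $\theta(\lambda)$ everywhere.

For a monoid $M$, let $B^{\mathrm{cy}}M$ be its cyclic bar construction. Its vertices are the elements of $M$, and its set of components is the quotient of $M$ by the equivalence relation generated by $gg'\sim g'g$. We write $K_g$ for the component containing $g$.

By [17, Lemma IV.3.1], there is a natural equivalence $\mathrm{THH}(\mathbb S[M])\simeq\mathbb S[B^{\mathrm{cy}}M]$, under which the Frobenius is induced by an equivariant map $B^{\mathrm{cy}}M\to(B^{\mathrm{cy}}M)^{hC_p}$ extending the diagonal of $M$. On components, this map lies over $g\mapsto g^p$. Consequently, the restriction of the Frobenius to $\mathbb S[K_g]$ factors equivariantly through $\mathbb S[K_{g^p}]^{tC_p}$.

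**Lemma 1.1.7.** *Let $f\in H(B^{\mathrm{cy}}M)$, $g\in M$, and $\lambda\in A$. If $f$ restricts to $\lambda_{K_{g^p}}$ on $K_{g^p}$, then $\psi f$ restricts to $(\varphi^{-1}\lambda)_{K_g}$ on $K_g$.*

*Proof.* By the factorization just recalled, the restriction of $\psi f$ to $K_g$ depends only on the restriction of $f$ to $K_{g^p}$. We may therefore assume that $f=\lambda_{B^{\mathrm{cy}}M}$. The projection $\mathbb S[B^{\mathrm{cy}}M]\to\mathbb S$ is cyclotomic, since it is induced by the monoid map $M\to1$. Now apply Lemma 1.1.5(1) and (3). ∎

### §1.2. The universal example

**Notation 1.2.1.** Let $P$ be the monoid of symbols $z^s$, for $s\in\mathbb Z[1/p]_{\ge0}$, with $z^sz^{s'}=z^{s+s'}$. Let $\Pi$ be the commutative monoid obtained from $P$ by adjoining an element $y$ with $y^2=zy$. Its elements are the $z^s$ and the $z^sy$, to which we assign weights $s$ and $s+1$.

Since $\Pi$ is commutative, the components of $B^{\mathrm{cy}}\Pi$ are indexed by its elements. We set
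$$
Z_s:=K_{z^s}\quad(s\ge0),\qquad Y_s:=K_{z^{s-1}y}\quad(s\ge1).
$$
The union of the $Z_s$ is $B^{\mathrm{cy}}P$. The $p$-th power map carries the indices of $Z_s$ and $Y_s$ to those of $Z_{ps}$ and $Y_{ps}$. Finally, for $s\geq0$ we put
$$
d(s):=\left\lfloor\frac{s+1}{2}\right\rfloor .
$$

**Proposition 1.2.2.** *The space $Z_s$ has the $\mathbb F_p$-homology of a point, and $Y_s$ has the $\mathbb F_p$-homology of a sphere of dimension $2d(s)-1$.*

*Proof.* Set $D:=\mathbb F_p[P]$ and $R:=\mathbb F_p[\Pi]=D[y]/(y^2-zy)$. The $\mathbb F_p$-homology groups of $B^{\mathrm{cy}}P$ and $B^{\mathrm{cy}}\Pi$ are the Hochschild homology groups of $D$ and $R$ over $\mathbb F_p$, compatibly with weights.

The ring $D$ is the union of the polynomial rings $\mathbb F_p[z^{1/p^i}]$. The Hochschild homology of each of these consists of functions and $1$-forms, and the transition maps kill the $1$-forms. Hence $\mathrm{HH}(D/\mathbb F_p)\simeq D$, which is the claim about $Z_s$. It also follows that
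$$
\mathrm{HH}(R/\mathbb F_p)\simeq \mathrm{HH}(R/\mathbb F_p)\otimes_{\mathrm{HH}(D/\mathbb F_p)}D\simeq \mathrm{HH}(R/D).
$$

We have $R\otimes_DR=R[y']/\big((y'-y)(y'+y-z)\big)$. Both factors are monic in $y'$, hence are nonzerodivisors in $R[y']$. So $R$ has a resolution by free $R\otimes_DR$-modules of rank one, whose differentials are alternately $y'-y$ and $y'+y-z$. Therefore $\mathrm{HH}(R/D)$ is computed by the complex
$$
R\xleftarrow{\ 0\ }R\xleftarrow{\ 2y-z\ }R\xleftarrow{\ 0\ }R\xleftarrow{\ 2y-z\ }\cdots,
$$
in which the generator in degree $i$ has weight $i$.

The element $2y-z$ is a nonzerodivisor, because its square is $z^2$ and $R$ is free over $D$. Thus the homology vanishes in positive even degrees. In degree $2d-1$, it is $R/(2y-z)$ with weights raised by $2d-1$.

The weight $w$ part of $R$ has dimension $1$ for $0\le w<1$ and dimension $2$ for $w\ge1$. So the weight $w$ part of $R/(2y-z)$ has dimension $1$ for $0\le w<2$, and is zero otherwise. For $s\ge1$, the positive degree homology of $Z_s\sqcup Y_s$ is therefore one-dimensional. It lies in the degree $2d-1$ for which $2d-1\le s<2d+1$, that is, $d=d(s)$. Since $Z_s$ is acyclic and $Y_s$ is connected, the claim about $Y_s$ follows. ∎

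**Notation 1.2.3.** For $s\ge1$, let $I_s\subseteq A$ be the kernel of the map $A\to H(Y_s)$ sending $\lambda\mapsto\lambda_{Y_s}$. We also set $I_0:=A$.

**Proposition 1.2.4.** *Let $s\ge1$. Then:*

1. *The map $A\to H(Y_s)$ is surjective.*
2. *We have $I_s\subseteq\xi^{d(s)}A$.*
3. *We have $I_{ps}\subseteq\varphi(I_s)$.*

*Proof.* Write $d=d(s)$, and let $W$ be the cofiber of $\mathbb S[Y_s]\to\mathbb S$. By Proposition 1.2.2, $W$ is a connective spectrum with the $\mathbb F_p$-homology of $S^{2d}$. Its $p$-completion is thus nonequivariantly the $p$-complete $2d$-sphere. It follows that the equivariant $T$-module $E:=\operatorname{map}(W,T)$ is nonequivariantly free on a generator in degree $-2d$.

The obstructions to lifting this generator to $E^{hS^1}$ lie in the groups $H^{i+1}(BS^1;\pi_{i-2d}E)$. These vanish, since $E$ has even homotopy groups. We obtain a class $U\in\pi_{-2d}(E^{hS^1})$, and multiplication by $U$ is an equivariant equivalence $\Sigma^{-2d}T\to E$. So $\pi_*(E^{hS^1})$ is free over $A[u,t]/(ut-\xi)$ on $U$.

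Now consider the exact sequence
$$
\pi_0(E^{hS^1})\to A\to H(Y_s)\to\pi_{-1}(E^{hS^1}).
$$
The last group is zero, which proves (1). The first group is $A\cdot u^dU$. The map $E^{hS^1}\to T^{hS^1}$ is $T^{hS^1}$-linear and carries $U$ into $\pi_{-2d}(T^{hS^1})=A\cdot t^d$. Hence $I_s\subseteq A\cdot u^dt^d=\xi^dA$, which proves (2).

For (3), let $\lambda\in I_{ps}$. The zero class in $H(B^{\mathrm{cy}}\Pi)$ restricts to $\lambda_{Y_{ps}}$ on $Y_{ps}$. By Lemma 1.1.7, the class $\psi(0)=0$ restricts to $(\varphi^{-1}\lambda)_{Y_s}$ on $Y_s$. That is, $\varphi^{-1}\lambda\in I_s$. ∎

**Corollary 1.2.5.** *Let $h,j\ge0$ and $0\le m<p^j$ be integers. Then every $\delta\in I_m$ satisfies*
$$
p^j\,v(\theta_j(\delta))\ \ge\ \frac{h(m+1)}{2}-\frac{p^h-1}{2(p-1)}.
$$

*Proof.* For $i\geq0$, set $d_i:=d(m/p^i)$. If $p^i\le m$, then Proposition 1.2.4 gives
$$
I_m\subseteq\varphi^i(I_{m/p^i})\subseteq(\varphi^i\xi)^{d_i}A .
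$$
If $p^i>m$, then $d_i=0$; this holds in particular for $i\ge j$. So $\delta$ is divisible by $(\varphi^i\xi)^{d_i}$ for every $i$, and Lemma 1.1.2 gives
$$
p^j\,v(\theta_j(\delta))\ \ge\ \sum_{i<j}p^id_i\ =\ \sum_{i\ge0}p^id_i\ \ge\ \sum_{i<h}p^id_i .
$$
Since $m$ is an integer, we have
$$
d_i=\left\lfloor\frac{m+p^i}{2p^i}\right\rfloor\ge\frac{m+p^i-(2p^i-1)}{2p^i}=\frac{m+1-p^i}{2p^i}.
$$
Multiplying by $p^i$ and summing over $0\le i<h$ gives the claim. ∎

### §1.3. The proof

**Definition 1.3.1.** Let $\eta\in H(\mathrm{THH}(\mathcal O))$ be the class of the completion map. For an associative $\mathcal O$-algebra $B$, the multiplication $\mathcal O\otimes B\to B$ is a map of $\mathbb E_1$-rings, and so induces
$$
\mathrm{act}:\mathrm{THH}(\mathcal O)\otimes\mathrm{THH}(B)\to\mathrm{THH}(B).
$$
An *equivariant trace* on $B$ is a class $\tau\in H(\mathrm{THH}(B))$ such that $\mathrm{act}^*\tau=\eta\boxtimes\tau$.

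For any $f\in H(\mathrm{THH}(B))$ and $b\in B$, we let $f(b)\in\mathcal O$ be the image of $b$ under $B\to\pi_0\mathrm{THH}(B)\to\pi_0(T)$.

*Proof of Theorem 0.4.1.* Choose a compatible system of $p$-power roots of $a$. This gives a map of multiplicative monoids $P\to\mathcal O$ sending $z^s\mapsto a^s$. Since $x^2=ax$, we also have a monoid map $\Pi\to B$ sending $z^s\mapsto a^s$ and $z^sy\mapsto a^sx$. These induce cyclotomic maps
$$
\rho:\mathbb S[B^{\mathrm{cy}}P]\to\mathrm{THH}(\mathcal O),\qquad \iota:\mathbb S[B^{\mathrm{cy}}\Pi]\to\mathrm{THH}(B).
$$

By Proposition 1.2.2, the map $A\to H(Z_1)$ is bijective. Let $\alpha\in A$ be the element such that $\rho^*\eta$ restricts to $\alpha_{Z_1}$ on $Z_1$. By Proposition 1.2.4(1), for each integer $m\ge1$ we may choose $c_m\in A$ such that $\iota^*\tau$ restricts to $(c_m)_{Y_m}$ on $Y_m$. Set $c_0:=0$. We claim that:

- **(a)** $\theta_j(\alpha)=a^{1/p^j}$;
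- **(b)** $\theta_j(c_{p^j})=(\psi^j\tau)(x)$;
- **(c)** $\delta_m:=c_{m+1}-\alpha c_m$ lies in $I_m$, for every integer $m\ge0$.

For (a), the class $\rho^*\eta$ is fixed by $\psi$, since it comes from a cyclotomic map. Applying Lemma 1.1.7 a total of $j$ times shows that its restriction to $Z_{1/p^j}$ is the pullback of $\varphi^{-j}\alpha$. Now evaluate at the vertex $z^{1/p^j}$.

For (b), we have $\psi^j(\iota^*\tau)=\iota^*(\psi^j\tau)$. By $j$ applications of Lemma 1.1.7, the restriction of this class to $Y_1$ is the pullback of $\varphi^{-j}c_{p^j}$. Now evaluate at the vertex $y$.

For (c), there is nothing to prove if $m=0$, so let $m\ge1$. The multiplication $P\times\Pi\to\Pi$ is a monoid map, and induces an equivariant map
$$
\mu:B^{\mathrm{cy}}P\times B^{\mathrm{cy}}\Pi\to B^{\mathrm{cy}}\Pi
$$
carrying $Z_1\times Y_m$ into $Y_{m+1}$. The two maps of $\mathbb E_1$-rings
$$
\mathbb S[P]\otimes\mathbb S[\Pi]\to\mathbb S[\Pi]\to B,\qquad \mathbb S[P]\otimes\mathbb S[\Pi]\to\mathcal O\otimes B\to B
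$$
are homotopic, because they agree on $\pi_0$, their source is connective, and $B$ is discrete. Applying $\mathrm{THH}$ and Definition 1.3.1, we find
$$
\mu^*\iota^*\tau=\rho^*\eta\boxtimes\iota^*\tau .
$$
On $Z_1\times Y_m$, the left side is the pullback of $c_{m+1}$ and the right side is the pullback of $\alpha c_m$. So $\delta_m$ pulls back to zero in $H(Z_1\times Y_m)$. The projection $Z_1\times Y_m\to Y_m$ is an $\mathbb F_p$-homology equivalence by Proposition 1.2.2, hence induces a bijection on $H$. This proves (c).

We now write
$$
c_{p^j}=\sum_{m=0}^{p^j-1}\alpha^{\,p^j-m-1}\,\delta_m
$$
and apply $\theta_j$. By (a), (c), and Corollary 1.2.5, the image of the $m$-th term has valuation at least
$$
\frac{h\,(p^j-m-1)}{2p^j}+\frac{h\,(m+1)}{2p^j}-\frac{p^h-1}{2(p-1)p^j}\ =\ v(a)-\frac{p^h-1}{2(p-1)p^j}.
$$
By (b), the same lower bound holds for $v((\psi^j\tau)(x))$, as desired.

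If $\tau$ is cyclotomic, then $\psi^j\tau=\tau$ for all $j$. Letting $j\to\infty$ gives $v(\tau(x))\ge v(a)$. ∎

## §2. Monoid algebras

In this section we prove Theorem 0.1.4. We lift the functionals $r_C$ to equivariant traces in §2.1, and apply Theorem 0.4.1 to them in §2.2.

### §2.1. Traces attached to normal subsets

**Construction 2.1.1.** Let $M$ be a monoid and $C\subseteq M$ a normal subset. Then $C$ is the set of vertices of a union of components of $B^{\mathrm{cy}}M$. Let
$$
\epsilon_C\in H(B^{\mathrm{cy}}M)=\prod_K H(K)
$$
be the class that is $1_K$ on these components and $0$ on the others. Using the equivalence of cyclotomic spectra $\mathrm{THH}(\mathcal O[M])\simeq\mathrm{THH}(\mathcal O)\otimes\mathbb S[B^{\mathrm{cy}}M]$, we define
$$
\tau_C:=\eta\boxtimes\epsilon_C\in H(\mathrm{THH}(\mathcal O[M])).
$$
This is an equivariant trace, because $\eta$ is a map of equivariant rings.

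As $\mathcal O[M]$ is $p$-torsion-free, the map $\mathcal O[M]\to\mathcal O\langle M\rangle$ is an equivalence of spectra modulo $p$. The same then holds after applying $\mathrm{THH}$, and after further tensoring with $\mathrm{THH}(\mathcal O)$. Hence $\tau_C$ extends uniquely to an equivariant trace on $\mathcal O\langle M\rangle$, which we denote by the same symbol.

**Proposition 2.1.2.** *We have $\tau_C(b)=r_C(b)$ for all $b\in\mathcal O\langle M\rangle$, and $\psi\tau_C=\tau_{C^{1/p}}$.*

*Proof.* The first formula holds by construction when $b$ is a scalar multiple of an element of $M$. Both sides are additive in $b$, hence $p$-adically continuous, so the formula holds in general.

Lemma 1.1.7, applied with $\lambda\in\{0,1\}$, gives $\psi\epsilon_C=\epsilon_{C^{1/p}}$. By Lemma 1.1.5, we then have
$$
\psi\tau_C=\psi\eta\boxtimes\psi\epsilon_C=\eta\boxtimes\epsilon_{C^{1/p}}=\tau_{C^{1/p}}
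$$
on $\mathcal O[M]$. The identity on $\mathcal O\langle M\rangle$ follows from the naturality of $\psi$ and the uniqueness of the extension. ∎

### §2.2. The proof

*Proof of Theorem 0.1.4.* Suppose first that $n=1$. Choose $a\in\mathcal O$ with $v(a)=h/2$. Then $x:=ae$ lies in $\mathcal O\langle M\rangle$ and satisfies $x^2=ax$. By Proposition 2.1.2,
$$
(\psi^j\tau_C)(x)=a\cdot r_{C^{1/p^j}}(e),
$$
so the inequality follows from Theorem 0.4.1.

For general $n$, we absorb the matrix units into the monoid. Let $M'$ consist of an identity element, an absorbing element $\mathbf 0$, and the triples $(i,g,l)$ with $1\le i,l\le n$ and $g\in M$. The product of $(i,g,l)$ and $(i',g',l')$ is $(i,gg',l')$ if $l=i'$, and is $\mathbf 0$ otherwise. We regard $\mathbf 0$ as a basis element of the monoid algebra, like any other element of $M'$. Writing $E_{il}$ for the matrix units, the assignment
$$
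gE_{il}\longmapsto (i,g,l)-\mathbf 0
$$
extends to a continuous, linear, multiplicative map $\mathrm M_n(\mathbb C_p\langle M\rangle)\to\mathbb C_p\langle M'\rangle$. The image $e'$ of $e$ is an idempotent whose coefficients have valuation at least $-h/2$.

For a normal subset $C\subseteq M$, set $C':=\{(i,g,i):1\le i\le n,\ g\in C\}$. The multiplication rule shows that $C'$ is normal and that $(C')^{1/q}=(C^{1/q})'$. Moreover, $r_{C'}(e')=r_C(e)$ for every normal $C$. So the inequality for $e$ follows from the one for $e'$.

For the final assertion, take $h=2k$ and $j\ge2k-1$. Then
$$
\frac{p^{2k}-1}{2(p-1)p^j}<\frac{p}{2(p-1)}\le1. \tag{2.2.1}
$$
An element of $\mathbb Q_p$ of valuation greater than $-1$ lies in $\mathbb Z_p$. ∎

## §3. Group algebras

We finish by deducing the results of §§0.2–0.3. Recall that $\mathbb C_p$ is algebraically closed and has infinite transcendence degree over $\mathbb Q$. Hence every finitely generated field $F_0$ of characteristic zero embeds in $\mathbb C_p$, and any embedding of a subfield of $F_0$ extends to $F_0$.

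*Proof of Theorem 0.2.1.* The matrix $e$ has finitely many nonzero coefficients, so an embedding and an integer $k$ as in (2) exist. Set $q:=p^{2k-1}$. Apply Theorem 0.1.4 with $C=\{1\}$, $h=2k$, and $j=2k-1$. Together with (2.2.1), it gives
$$
v\Big(\kappa(e)+\sum_{g\ne1,\ g^q=1}\operatorname{tr}(e_g)\Big)>-1 .
$$
By hypothesis, $v(\kappa(e))\le-1$. So some term of the sum is nonzero, which proves (2). A suitable power of the resulting element $g$ has order $p$, which proves (1). ∎

*Proof of Theorem 0.2.2.* The coefficients of $e$ are bounded, so Theorem 0.1.4 applies for some $h$. The hypothesis on $G$ says that $\{1\}^{1/p^j}=\{1\}$ for all $j$. Letting $j\to\infty$ gives $v(\kappa(e))\ge0$. ∎

*Proof of Theorem 0.3.1.* The $p$-th power map is injective on elements of finite order prime to $p$, and it commutes with conjugation. It follows that
$$
S_p(g)=S_p(g^{p^j})^{1/p^j}\qquad\text{for all }j\ge0 .
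$$
Let $F_0\subseteq F$ be the field generated by the coefficients of $e$, and put $r:=r_{S_p(g)}(e)\in F_0$. Given an embedding $\sigma:F_0\to\mathbb C_p$, apply Theorem 0.1.4 to $\sigma(e)$ with $C=S_p(g^{p^j})$. The bound does not depend on $C$, so letting $j\to\infty$ gives $\sigma(r)\in\mathcal O$.

If $r$ were transcendental, some embedding would send it to an element of negative valuation. So $r$ is algebraic, and all roots in $\mathbb C_p$ of its monic minimal polynomial lie in $\mathcal O$. That polynomial therefore has coefficients in $\mathbb Q\cap\mathcal O=\mathbb Z_{(p)}$.

Finally, the $p$-part of an element of finite order commutes with its prime-to-$p$ part. So if the centralizer of $g$ has no element of order $p$, then $S_p(g)$ is the conjugacy class of $g$. ∎
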